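\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minimal submanifolds of congruence hyperbolic manifolds]{Minimal submanifolds and higher systoles of congruence hyperbolic manifolds}
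\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the volume of closed minimal submanifolds in the principal congruence covers of prime level of a closed arithmetic hyperbolic orbifold of simplest type. In every dimension $k\geq 7$, and in any codimension, the exponent is that of totally geodesic submanifolds. This determines the growth exponent of the $k$-systole along a positive proportion of the covers. The main new ingredient is a closing lemma proved by the determinant method on spin groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic $n$-manifold. Its $k$-systole $\sys_k(M)$, with coefficients in $\Z$ or $\Z/2$, is the least volume of a homologically nontrivial $k$-cycle. A cycle of least volume defines a stationary integral varifold \cite{Federer,Fleming}, that is, a closed minimal submanifold which may have singularities and multiplicities. The basic lower bound for such objects is due to Anderson.

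\begin{theorem}[\cite{Anderson}]\label{thm:anderson}
A nonzero stationary integral $k$-varifold in $M$ has at least the volume of a ball in $\HH^k$ whose radius is the injectivity radius of $M$.
\end{theorem}

Along principal congruence covers of an arithmetic manifold, the injectivity radius grows like the logarithm of the volume. The $k$-systole therefore grows at least like a power of the volume once $k\geq2$. Totally geodesic cycles give upper bounds of the same shape, with a larger exponent. We address the problem of finding the true exponent, in the following setting.
\begin{itemize}
\item $F\neq\Q$ is a totally real number field with ring of integers $\OO$. We put $V=F^{n+1}$ and $L=\OO^{n+1}$, with standard basis $e_0,\dots,e_n$.
\item $Q$ is a diagonal quadratic form on $V$ with coefficients in $\OO$. It has signature $(n,1)$, with $Q(e_0)<0$, and is positive definite at all other real places.
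\item $\fq\subset\OO$ is a prime ideal of large norm $q$, and $\Gamma(\fq)$ is the group of isometries of $L$ that are trivial modulo $\fq$ and preserve the sheet $\HH^n$ of the hyperboloid.
\end{itemize}
The closed manifold $M_\fq=\Gamma(\fq)\backslash\HH^n$ has volume $\asymp q^{n(n+1)/2}$. The span of $e_0,\dots,e_k$ defines in it a closed totally geodesic $k$-manifold of volume $\asymp q^{k(k+1)/2}$. Put
\[
\alpha_k=\min\Big\{\frac{k(k+1)}2,\ \frac{(k-1)(3k+7)}6\Big\},
\]
so that $\alpha_k=k(k+1)/2$ for all $k\geq7$.

\begin{theorem}[Volume of minimal submanifolds]\label{thm:main}
Let $4\leq k<n$ and $\varepsilon>0$. If $q$ is large enough in terms of $F,Q,\varepsilon$, then every nonzero stationary integral $k$-varifold $B$ in $M_\fq$ satisfies
\[
\vol(B)\geq q^{\alpha_k-\varepsilon}.
\]
In particular, for $k\geq7$ the least such volume is $q^{k(k+1)/2+o(1)}$.
\end{theorem}

\subsection{Some context}

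Gromov \cite[\S3.C]{Gromov} studied systoles of congruence covers and observed the logarithmic growth of $\sys_1$. The best constant for the spin covers of manifolds as above was found by Murillo \cite{Murillo}; its sharpness is shown in the appendix with D\'oria. Together with Theorem~\ref{thm:anderson}, his result gives
\[
\vol(B)\gg q^{2(k-1)}.
\]
To our knowledge, this is the best exponent in the literature for the present problem. It is linear in $k$, whereas the upper bound is quadratic.

Guth and Lubotzky \cite{GL} used the power growth of $\sys_2$ in dimension $4$ to construct quantum codes. The exponent of their distance lies between $1/5$ and $3/10$ \cite{Murillo,GL}. Belolipetsky and Weinberger \cite{BW} studied the growth of $k$-systoles for general arithmetic manifolds; the sharp constants they record below the top dimension all concern $k=1$. Fr\k{a}czyk and Lowe \cite{FL} showed that minimal submanifolds of low codimension in certain higher rank and octonionic manifolds have volume proportional to the ambient volume. They play monotonicity against the decay of matrix coefficients. The last step of our proof is of this kind, but it only applies after the problem has been moved into a totally geodesic submanifold.

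\begin{remark}
For $k=4,5,6$ we obtain the exponents $19/2$, $44/3$, $125/6$, short of the upper bounds $10$, $15$, $21$. We prove nothing new for $k=2,3$. In particular, the four-dimensional case of \cite{GL} is not settled here.
\end{remark}

\subsection{An application: Systoles and codes}

\begin{corollary}\label{cor:sys}
Let $7\leq k<n$. With coefficients in $\Z$ or $\Z/2$ we have
\[
\sys_k(M_\fq)\geq\vol(M_\fq)^{\frac{k(k+1)}{n(n+1)}+o(1)}\qquad(q\to\infty),
\]
with equality along a set of primes $\fq$ of positive density.
\end{corollary}

For $n=2k\geq14$ and these primes, the middle-dimensional homological code of $M_\fq$ therefore has distance $N^{(k+1)/(4k+2)+o(1)}$, where $N$ is its length; see \S\ref{sec:sys}.

\subsection{Some ideas of the proof of Theorem~\ref{thm:main}}

From each point of $B$ issue at least about $e^{(k-1)t}$ paths of length $t$. If $\vol(B)<q^{\alpha_k-\varepsilon}$, they must start to collide at a time $t=\tau\log q$ with $\tau<\alpha_k/(k-1)$. This is the counting behind the Moore bound for graphs \cite{AHL}. We cannot exclude collisions, as $M_\fq$ has many loops of this length, so we study their algebraic structure instead.

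\subsubsection{From collisions to invariance}
The homotopy classes of short paths between two points form a finite subset of the congruence group. Consider the polynomials of bounded degree that vanish on it. By the pigeonhole principle, their zero set $Y$ does not change when the endpoint takes a step forward and a different step back. Near a collision such moves generate a large group. Minimality of $B$ forces its Zariski closure to contain $\Spin(W)$ with $\dim W\geq k+1$, and so $Y$ is invariant under $\Spin(W)$.

\subsubsection{From invariance to a periodic orbit}
Our closing lemma (Proposition~\ref{prop:closing}) says that $W$ is then rational, has dimension exactly $k+1$, and is unique. Uniqueness lets us slide the time window along a much longer path without changing $W$. So many long paths in $B$ follow one closed totally geodesic $k$-manifold. By the spectral gap of that manifold, $B$ must come close to a large part of it.

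The pairing of a closing lemma with the uniform spectral gap of periodic orbits is familiar from effective equidistribution \cite{EMV,Wieser}, and a stabilization argument for Zariski closures is used in \cite{LMMSW}. Those results do not track exponents, while here the exponent must be exact. We reach it with the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB}. Linear functions on the Clifford algebra handle $\tau<(k+2)/2$. The remaining $1/(k-1)$ comes from polynomials of high degree (Lemma~\ref{lem:orders}).

\subsection{Overview of this article}
\begin{itemize}
\item In \S\ref{sec:prelim} we collect facts on spin groups and their congruence quotients.
\item In \S\ref{sec:closing} we prove the closing lemma.
\item In \S\ref{sec:paths} we construct paths on a stationary varifold and study their collisions.
\item In \S\ref{sec:proof} we prove Theorem~\ref{thm:main}.
\item In \S\ref{sec:sys} we deduce Corollary~\ref{cor:sys}.
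\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic setup}
Fix $4\leq k<n$. We always take $q$ large; in particular $\fq$ is unramified and prime to $2\prod Q(e_i)$. Implicit constants may depend on $F$, $Q$ and on parameters fixed before $q$. They never depend on $\fq$, on $B$, or on a subspace of $V$. We write $\langle\cdot,\cdot\rangle$ for the bilinear form with $\langle v,v\rangle=Q(v)$. Since $F\neq\Q$, the form is anisotropic over $F$, so every $F$-subspace of $V$ is nondegenerate. A subspace $W\subset V\otimes\R$ of signature $(k',1)$ defines a totally geodesic subspace $P_W\subset\HH^n$ of dimension $k'$.

\subsection{Clifford algebras}
For this material see \cite{Chevalley,Meinrenken}. Let $\Cl(V)=\Cl^+(V)\oplus\Cl^-(V)$ be the Clifford algebra, with $v^2=Q(v)$ and reversal $x\mapsto x^*$. The monomials in $e_0,\dots,e_n$ identify $\Cl(V)$ with $\ext V$. They also identify $\Cl(L)$ with $\ext L$, and $\Cl(U)$ with $\ext U$ for every subspace $U$. The Clifford product is the wedge product plus terms of lower degree. The form induced by $\langle\cdot,\cdot\rangle$ on $\ext V$ is invariant under left and right multiplication by $\Spin(V)$. If $U$ is nondegenerate, then $\Spin(U)=\Spin(V)\cap\Cl^+(U)$ spans $\Cl^+(U)$ and has Lie algebra $\ext^2U$.

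\begin{lemma}\label{lem:cliff}
\begin{enumerate}
\item Let $W,W'\subset V\otimes\C$ be nonzero and nondegenerate. The span of $\Cl^+(W')\Cl^+(W)$ has dimension at least $2^{\dim(W+W')-2}$. It equals $\Cl^+(W+W')$ if $W\cap W'$ contains an anisotropic vector.
\item Let $U$ be an $F$-subspace and $\gamma\in\Spin(V)(F)$. If $\gamma x\in\Cl^+(U)$ for some nonzero $F$-rational $x\in\Cl^+(U)$, then $\gamma\in\Cl^+(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra $\Cl^+(W+W')$ is spanned by $\Cl^+(W')\Cl^+(W)$ and $\Cl^-(W')\Cl^-(W)$. For anisotropic $u'\in W'$ and $u\in W$, the second set equals both $u'\Cl^+(W')\Cl^+(W)u$ and $\Cl^+(W')u'u\Cl^+(W)$. For the last claim take $u'=u$.

(2) Any $e\in U^\perp$ commutes with $x$ and $\gamma x$, so $(\gamma^{-1}e\gamma-e)x=0$. Nonzero vectors of $V$ are invertible, so $\gamma$ commutes with $e$. An even element commuting with $U^\perp$ lies in $\Cl^+(U)$.
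\end{proof}

We use the classical Cayley chart on $\Spin(U)$. For $X\in\ext^2U$ put $E(X)=\sum_iX^{\wedge i}/i!$. Its coordinates are the principal Pfaffians of $X$, and
\[
\nu(X):=E(X)E(X)^*=1+O(|X|^2)
\]
is a scalar. The elements of $\Spin(U)$ with nonzero scalar part are exactly the elements
\begin{equation}\label{eq:chart}
g=\nu(X)^{-1/2}E(X),\qquad\nu(X)\neq0.
\end{equation}
Such an element acts on $U$ by $(1+\hat X)(1-\hat X)^{-1}$, where $\hat Xv=\frac12(Xv-vX)$.

\subsection{Congruence subgroups}
Let $\Lambda=\Spin(V)\cap\Cl^+(L)$, and let $\Lambda(\fq)$ be the kernel of reduction modulo $\fq$. The group $\Lambda$ acts cocompactly on $\HH^n$. An element of $\Lambda$ acting trivially on $L/\fq L$ is $\pm1$ modulo $\fq$. Hence $\Lambda(\fq)$ embeds in $\Gamma(\fq)$ with bounded index, and it suffices to prove Theorem~\ref{thm:main} for $\Lambda(\fq)\backslash\HH^n$. The injectivity radius of this manifold tends to infinity with $q$.

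If $g\in\Lambda(\fq)\cap\Spin(U)$, then in \eqref{eq:chart} we have $X\in\fq\ext^2(U\cap L)_\fq$, and the square root is the one congruent to $1$. In particular,
\begin{equation}\label{eq:div}
\text{the component of $g$ in $\ext^{2i}L$ is divisible by $\fq^i$.}
\end{equation}

For an $F$-subspace $W$ of signature $(k,1)$, put $\Lambda_W=\Lambda\cap\Spin(W)$ and $\Lambda_W(\fq)=\Lambda(\fq)\cap\Spin(W)$.

\begin{lemma}\label{lem:index}
The stabilizer of $W$ in $\Lambda(\fq)$ is $\Lambda_W(\fq)$, and $[\Lambda_W:\Lambda_W(\fq)]\gg q^{k(k+1)/2}$ uniformly in $W$.
\end{lemma}

\begin{proof}
The stabilizer acts on the totally definite lattice $W^\perp\cap L$ through a finite group, and trivially modulo $\fq$. So it acts trivially there.

By strong approximation, $\Lambda_W$ is dense in $\Spin(W)(F_\fq)\cap\Cl^+(L_\fq)$. This group contains \eqref{eq:chart} whenever $X\in\ext^2(W\cap L)_\fq$ and $\nu(X)$ is a nonzero square modulo $\fq$. Distinct residues of $X$ give distinct residues of $g$. Modulo $\fq$, the variety $\rho^2=\nu(X)$ has bounded degree and dimension $k(k+1)/2$, and $(X,\rho)=(0,1)$ is a smooth rational point. The Lang--Weil estimate concludes.
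\end{proof}

The manifolds $Z=\Lambda_W(\fq)\backslash P_W$ have a spectral gap that is uniform in $W$ and $\fq$. This is due to Burger and Sarnak \cite{BS}; see also \cite{Clozel} and \cite[\S6]{EMV}. We use it in the following form.

\begin{theorem}\label{thm:gap}
There is $\kappa\in(0,1)$, independent of $W$ and $\fq$, with the following property. The operator $\mathcal A_r$ of integration over balls of radius $r\geq1$ in $P_W$ has norm $\ll e^{(k-1-\kappa)r}$ on the functions of mean zero in $L^2(Z)$.
\end{theorem}

\section{A closing lemma}\label{sec:closing}

For $y,z\in\HH^n$, the \emph{cluster} of radius $r$ is the finite set
\[
\CC(y,z;r)=\{\gamma\in\Lambda(\fq):\dd(y,\gamma z)\leq r\}.
\]
Given an integer $T$, the \emph{hull} of a cluster $\CC$ is the common zero set in $\Spin(V)(\C)$ of all polynomials on $\Cl^+(V)$ of degree at most $2T$ that vanish on $\CC$.

\begin{proposition}[Closing lemma]\label{prop:closing}
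Let $2\leq\tau<\alpha_k/(k-1)$. There is $T\geq1$ such that the following holds for large $q$. Let $\CC\ni1$ be a cluster of radius at most $\tau\log q$, with hull $Y$. Suppose that $Y\cdot\Spin(W)=Y$ for a nondegenerate subspace $W\subset V\otimes\R$ of dimension at least $k+1$. Then:
\begin{enumerate}
\item $W$ is defined over $F$ and has dimension $k+1$.
\item $W$ is the only $F$-subspace $W'$ of dimension $k+1$ with $\Spin(W')\subset Y$.
\end{enumerate}
\end{proposition}

The hypothesis on $\tau$ amounts to the two inequalities
\begin{equation}\label{eq:tau}
\tau<\frac{k+1}2+\frac23,\qquad\tau<\frac{k+2}2+\frac1{k-1}.
\end{equation}

Let $\CC=\CC(y,z;r)$ be as in the proposition. Fix $o\in\HH^n$, and choose $g_y,g_z\in\Lambda$ moving $o$ to within $O(1)$ of $y$ and $z$. Put $\gamma^\flat=g_y^{-1}\gamma g_z$. For $\gamma\in\CC$ the coordinates of $\gamma^\flat$ lie in $\OO$. By the Cartan decomposition they are $\ll q^{\tau/2}$ at the identity embedding, and they are bounded at the other embeddings. So if $\varphi_1,\dots,\varphi_m$ are monomials of bounded degree in these coordinates, and $\gamma_1,\dots,\gamma_m\in\CC$, then
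\begin{equation}\label{eq:arch}
\big|\mathrm N_{F/\Q}\det(\varphi_i(\gamma_j))\big|\ll q^{\frac\tau2\sum_i\deg\varphi_i}.
\end{equation}

\subsection{Linear functions}
Let $A\subset\Cl^+(V)$ be the $F$-span of $\CC$. We use the same letter for its extensions of scalars. Note that $Y\subset A$.

\begin{lemma}\label{lem:dim}
If $A\cdot\ext^2W\subset A$ for a subspace $W\subset V\otimes\C$ of dimension $k+1$, then $\dim A<3\cdot2^k$.
\end{lemma}

\begin{proof}
The condition on $W$ is algebraic and defined over $F$. We may therefore take $W$ to be defined over a finite extension of $F_\fq$. Over its ring of integers, choose a basis $w_0,\dots,w_n$ of $L$ such that $w_0,\dots,w_k$ span $W$. Order the wedge monomials $w_I$ first by $|I|$ and then by $\sum_{i\in I}2^i$. Let $\mathcal I$ be the set of leading monomials of the reduction of $A\cap\Cl^+(L)$ modulo the maximal ideal. It has $m=\dim A$ elements.

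Let $J\subset\{0,\dots,k\}$ be a pair. If $I\in\mathcal I$ is disjoint from $J$, then right multiplication by $w_J$ shows that $I\cup J\in\mathcal I$. Hence the mean of $|I\cap J|$ over $\mathcal I$ is at least $1$. Averaging over $J$, the mean of $|I\cap\{0,\dots,k\}|$ is at least $(k+1)/2$. At most $2^k$ of the sets $I$ are contained in $\{0,\dots,k\}$. Therefore
\[
\frac1m\sum_{I\in\mathcal I}|I|\geq\frac{k+1}2+1-\frac{2^k}m.
\]

The Pl\"ucker coordinate of $A$ indexed by $\mathcal I$ is a unit when the Pl\"ucker vector is normalized to be primitive. Let $\gamma_1,\dots,\gamma_m\in\CC$ be a basis of $A$. By \eqref{eq:div}, their minor indexed by $\mathcal I$ is divisible by $\fq^{\sum|I|/2}$, and hence so are all their maximal minors. The same then holds for the $\gamma_j^\flat$. One of these minors is nonzero, so \eqref{eq:arch} gives $\frac1m\sum|I|\leq\tau+o(1)$. The first inequality in \eqref{eq:tau} yields $2^k/m>1/3$.
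\end{proof}

\begin{lemma}\label{lem:good}
If $A=\Cl^+(U)$ with $\dim U=k+2$, then $Q$ is nondegenerate on $U\cap L$ modulo $\fq$.
\end{lemma}

\begin{proof}
Put $N=k+2$ and $m=2^{N-1}$, and choose a basis $\gamma_1,\dots,\gamma_m\in\CC$ of $A$. Its Gram determinant is nonzero and equals that of the $\gamma_j^\flat$, so it has norm $\ll q^{m\tau}$. By \eqref{eq:div}, it is divisible at $\fq$ by $\fq^{mN/2}\operatorname{disc}(U\cap L)^{m/2}$. If $\fq$ divided the discriminant, we would get $\tau\geq(k+3)/2-o(1)$, contrary to \eqref{eq:tau}.
\end{proof}

\subsection{Polynomials of high degree}
Let $U$ be an $F$-subspace of dimension $N=k+2$. Let $R=F[\Spin(U)]$, and let $R_j\subset R$ consist of the restrictions of polynomials of degree at most $j$ on $\Cl^+(U)$, with $R_j=0$ for $j<0$. The degree of $\varphi\in R$ is the least $j$ with $\varphi\in R_j$. Put
\[
D(j)=\sum_{i\leq j}i\dim(R_i/R_{i-1}).
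\]
Let $\Theta_0(j)$ be the largest possible sum of the orders of vanishing at $1$ of the members of a basis of $R_j$. These numbers are unchanged by extension of scalars, so they depend only on $N$ and $j$.

\begin{lemma}\label{lem:orders}
Degrees in $R$ add under multiplication, and
\[
\liminf_{j\to\infty}\frac{2\Theta_0(j)}{D(j)}\geq\frac N2+\frac{N+4}{N(N-1)}.
\]
\end{lemma}

\begin{proof}
We may work over $\C$. The closure of $\C^\times\cdot\Spin(U)$ is the cone of even pure spinors, that is, the highest weight cone of a half-spin representation of $\Spin(U\oplus U^*)$. Let $S=\bigoplus S_j$ be its coordinate ring. We have $\dim S_j\sim cj^a$ for some $c>0$, where $a=N(N-1)/2$. Restriction embeds $S_j$ in $R$, and $R_j=S_j\oplus S_{j-1}$ by parity under $g\mapsto-g$. Thus
\[
\bigoplus_jR_j/R_{j-1}=S/(\langle g,g\rangle),\qquad D(j)\sim\frac{2a}{a+1}\,cj^{a+1}.
\]
The ring $S$ is factorial \cite{VP}. The quadratic form $\langle g,g\rangle$ is irreducible in $S$: a linear factor would be an odd invertible function on $\Spin(U)$, whereas invertible functions on a connected semisimple group are constant. So the graded ring above is a domain, and degrees add.

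Put $\rho=\nu(X)^{1/2}$. In the chart \eqref{eq:chart} we have $S_j=\rho^{-j}\mathcal P_j$, where $\mathcal P_j\subset\C[X]$ is spanned by the products of $j$ principal Pfaffians, the empty Pfaffian being $1$. The spaces $\mathcal P_j$ are graded and increasing. The operator acting on $\ext^{2i}U$ by $i-N/4$ belongs to the Lie algebra of $\Spin(U\oplus U^*)$, so it has trace zero on $S_j$. Hence a homogeneous basis of $\mathcal P_j$ has mean degree $jN/4$.

Choose a homogeneous basis of $\mathcal P_j$ containing a basis of each $\mathcal P_i$ with $i\leq j$. For a member $\psi$ of it, let $i(\psi)$ be the least $i$ with $\psi\in\mathcal P_i$. Consider the functions
\[
\rho^{-j}\psi\quad\text{for all }\psi,\qquad\rho^{-j}(\rho-1)^{j-i(\psi)}\psi\quad\text{for }i(\psi)<j.
\]
They lie in $R_j$, and there are $\dim R_j$ of them. Since $\Spin(U)$ is connected and contains $-1$, the functions $1$ and $\rho$ are linearly independent over $\C(X)$. For $e\geq1$, write $(\rho-1)^e=u_e+v_e\rho$ with polynomials $u_e,v_e$. Then $v_e(0)=(-2)^{e-1}\neq0$. The polynomials $v_{j-i(\psi)}\psi$ thus have independent lowest terms, and our functions form a basis of $R_j$.

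As $\rho-1$ vanishes to order $2$, we obtain
\[
\Theta_0(j)\geq\frac{jN}4\dim S_j+\frac{(j-1)N}4\dim S_{j-1}+2\sum_{i<j}\dim S_i\sim\Big(\frac N2+\frac2{a+1}\Big)cj^{a+1}.
\]
Dividing by $D(j)/2$ gives the claim.
\end{proof}

Since $N\geq6$, we have $\frac{N+4}{N(N-1)}\geq\frac1{N-3}=\frac1{k-1}$. By the second inequality in \eqref{eq:tau}, we can now fix $T$ such that
\begin{equation}\label{eq:T}
\Theta_0(T)>\tfrac\tau2D(T).
\end{equation}

\begin{lemma}\label{lem:hyp}
Suppose that $A=\Cl^+(U)$, and let $W\neq W'$ be $F$-hyperplanes of $U$. Then $\Spin(W')\Spin(W)\not\subset Y$.
\end{lemma}

\begin{proof}
Suppose otherwise. Let $e,e'\in U$ be normal vectors to $W,W'$, primitive at $\fq$, and put
\[
f(g)=\langle geg^*,e'\rangle-\langle e,e'\rangle.
\]
This function is even and nonconstant, so it has degree $2$. Its zero scheme is the preimage of the quadric
\[
\{v\in U:Q(v)=Q(e),\ \langle v,e'\rangle=\langle e,e'\rangle\}
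\]
under the smooth map $g\mapsto geg^*$, whose fibres are connected. The quadric is integral, and the $\Spin(W')$-orbit of $e$ is dense in it because $e$ is not parallel to $e'$. Hence $\varphi\in R$ vanishes on $\Spin(W')\Spin(W)$ if and only if $f$ divides $\varphi$.

\emph{Two norms.} Expand $\varphi\in R\otimes F_\fq$ as a power series in $X$, using a basis of $(U\cap L)_\fq$. Let $\|\varphi\|$ be the largest absolute value of a coefficient. Let $\|\varphi\|'$ be the same quantity for $\varphi(\pi X)$, where $\pi$ is a uniformizer and $|\pi|=1/q$. Both norms are multiplicative. Monomials in the coordinates of $g^\flat$ satisfy $\|\varphi\|\leq1$, and $|\varphi(\gamma)|\leq\|\varphi\|'$ for $\gamma\in\CC$.

Let $q^{\Theta(j)}$ be the index of the unit ball of $\|\cdot\|$ in the unit ball of $\|\cdot\|'$, on $R_j\otimes F_\fq$. A basis of the smaller ball adapted to the order of vanishing shows that $\Theta(j)\geq\Theta_0(j)$.

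We claim that $\|f\|=1$ and $\|f\|'\geq q^{-2}$. Indeed,
\[
f=2\langle\hat Xe,e'\rangle-2\langle\hat Xe,\hat Xe'\rangle+O(|X|^3).
\]
By Lemma~\ref{lem:good}, $\hat Xe$ runs through $e^\perp$ modulo $\fq$. So the linear term is nonzero modulo $\fq$ unless $e$ and $e'$ are parallel modulo $\fq$, and in that case the quadratic term is nonzero.

\emph{The determinant.} Let $j\leq T$. Let $(J,\CC')$ be one of the pairs
\[
(R_j,\CC),\qquad(R_j/fR_{j-2},\ \CC\cap\{f=0\}).
\]
Let $q^{\Theta(J)}$ be the index between the images of the two unit balls in $J\otimes F_\fq$. Choose a basis of $J$ consisting of monomials in the coordinates of $g^\flat$ and adapted to the degree filtration. Let $D(J)$ be the sum of their degrees.

Suppose that no nonzero element of $J$ vanishes on $\CC'$. Then this basis has a nonzero determinant at suitable points of $\CC'$. Evaluation sends the larger ball to integral vectors, so the determinant is divisible by $\fq^{\Theta(J)}$. By \eqref{eq:arch},
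\begin{equation}\label{eq:det}
\Theta(J)\leq\tfrac\tau2D(J)+o(1).
\end{equation}

\emph{Conclusion.} For $J=R_T$, the inequality \eqref{eq:det} contradicts \eqref{eq:T}. So some nonzero element of $R_T$ vanishes on $\CC$. Write it as $f^i\psi$ with $f\nmid\psi$; then $\deg\psi\leq T$, and $\psi$ vanishes on $\CC\setminus\{f=0\}$.

Suppose that $\varphi\in R_j$ vanishes on $\CC\cap\{f=0\}$. Then $\varphi\psi$ has degree at most $2T$ and vanishes on $\CC$, hence on $\Spin(W')\Spin(W)$. So $f$ divides $\varphi$, and $\varphi\in fR_{j-2}$. Thus \eqref{eq:det} applies to $J=R_j/fR_{j-2}$ for every $j\leq T$.

By multiplicativity of the norms and additivity of the degree,
\begin{align*}
\Theta(J)&\geq\Theta(j)-\Theta(j-2)-2\dim R_{j-2},\\
D(J)&=D(j)-D(j-2)-2\dim R_{j-2}.
\end{align*}
Since $\tau\geq2$, it follows that
\[
\Theta(j)-\Theta(j-2)\leq\tfrac\tau2\big(D(j)-D(j-2)\big)+o(1).
\]
Summing over $j=T,T-2,\dots$ contradicts \eqref{eq:T}.
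\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
We have $A\cdot\Cl^+(W)\subset A$, so $\dim A<3\cdot2^k$ by Lemma~\ref{lem:dim}.

We first prove (2), assuming that $W$ is defined over $F$ and has dimension $k+1$. Suppose that $W'\neq W$, and put $U=W+W'$. Then $Y\supset\Spin(W')\Spin(W)$, so $A\supset\Cl^+(W')\Cl^+(W)$. By Lemma~\ref{lem:cliff}(1) we have $\dim U\leq k+3$. Thus $W\cap W'\neq0$, and the same lemma gives $A\supset\Cl^+(U)$. The bound on $\dim A$ forces $\dim U=k+2$.

If some $\gamma\in\CC$ lay outside $\Cl^+(U)$, then $\gamma\Cl^+(W)\subset A$ would meet $\Cl^+(U)$ trivially, by Lemma~\ref{lem:cliff}(2). This would give $\dim A\geq2^k+2^{k+1}$. Hence $A=\Cl^+(U)$, which contradicts Lemma~\ref{lem:hyp}.

For (1), let $\mathfrak s$ be the Lie algebra of the right stabilizer of $Y$. It is defined over $F$, so it contains $\ext^2W^\sigma$ for all $\sigma\in\operatorname{Aut}(\C/F)$. As above, $\dim(W+W^\sigma)\leq k+3$. So $W\cap W^\sigma$ has codimension at most $2$ in $W$. As $\dim W\geq5$, this intersection contains an anisotropic vector $u$.

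For $w,w'\perp u$, the bracket $[u\wedge w,u\wedge w']$ is a nonzero multiple of $w\wedge w'$. Adding one conjugate at a time, we obtain $\ext^2U\subset\mathfrak s$ for the $F$-subspace $U=\sum_\sigma W^\sigma$. If $\dim U>k+1$, then two distinct $F$-subspaces of $U$ of dimension $k+1$ contradict the case already treated. Therefore $W=U$ has dimension $k+1$.
\end{proof}

\section{Paths on a stationary varifold}\label{sec:paths}

Let $B$ be a nonzero stationary integral $k$-varifold in $\Lambda(\fq)\backslash\HH^n$, and let $\mathcal S\subset\HH^n$ be the preimage of its support. We will use that geodesic quadrilaterals are uniformly thin. We will also use that, if $x'$ is the nearest point to $x$ in a closed convex set, then
\begin{equation}\label{eq:proj}
\dd(x,w)\geq\dd(x,x')+\dd(x',w)-O(1)\quad\text{for all $w$ in that set.}
\end{equation}

\subsection{Branching}

\begin{lemma}\label{lem:branch}
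Let $x\in\mathcal S$, let $\Pi$ be a hyperplane at distance $2$ from $x$, and let $C,\ell\geq1$. The closed half-space bounded by $\Pi$ and containing $x$ contains $\gg_Ce^{(k-1)\ell}$ points of $\mathcal S$ at distance $\ell$ from $x$ and at distance at least $C$ from each other.
\end{lemma}

\begin{proof}
Let $h$ be the hyperbolic sine of the signed distance to $\Pi$, and let $\chi_y=\cosh\dd(\cdot,y)$. Each of these functions has Hessian equal to itself times the metric. Moreover $|\nabla h|^2=1+h^2$ and $|\nabla\chi_y|^2=\chi_y^2-1$. So for every tangent $k$-plane $E$,
\[
\tr_E\nabla^2(1+h^2)^{-1/2}\leq(2-k)h^2(1+h^2)^{-3/2},\qquad\tr_E\nabla^2\chi_y^{1-k}\leq0.
\]
Take a maximal set $y_1,\dots,y_m$ as in the statement, and put
\[
u=(1+h^2)^{-1/2}+(\cosh C)^{k-1}\sum_i\chi_{y_i}^{1-k}.
\]
Let $\Omega$ be the part of the open ball of radius $\ell$ about $x$ on the same side of $\Pi$ as $x$. Then $u\geq1$ on $\mathcal S\cap\partial\Omega$.

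Suppose that $u(x)<t<1$. The vector field $-(t-u)_+^2\nabla u$ vanishes near $\mathcal S\cap\partial\Omega$. It can therefore be cut off to have compact support in $\Omega$ without changing it near $\mathcal S\cap\Omega$. Its divergence along $E$ is
\[
2(t-u)_+|\nabla_Eu|^2-(t-u)_+^2\tr_E\nabla^2u.
\]
This is nonnegative, and positive near $x$, contradicting stationarity. Hence $u(x)\geq1$. As $1/\cosh2<1/2$, the lemma follows.
\end{proof}

Let $\mathcal N\subset\mathcal S$ be a maximal $1$-separated $\Lambda(\fq)$-invariant set. By the monotonicity formula, it consists of $\ll\vol(B)$ orbits.

Let $\ell$ be a large constant. A \emph{state} is a pair $(x^-,x)$ of points of $\mathcal N$ with $|\dd(x^-,x)-\ell|\leq1$. Its \emph{position} is $x$, and distances between states refer to positions. Apply Lemma~\ref{lem:branch} with $\Pi$ perpendicular to the segment $[x,x^-]$ and crossing it, and replace the resulting points by points of $\mathcal N$ within distance $1$. In this way we assign to every state, $\Lambda(\fq)$-equivariantly, exactly $b$ successors $(x,x^+)$, where
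\[
b\asymp e^{(k-1)\ell}.
\]
A \emph{path} is a sequence of states, each a successor of the previous one.

By \eqref{eq:proj}, the Gromov products $(x^-|x^+)_x$ are bounded. The local-to-global principle for quasigeodesics gives a constant $C_1$, independent of $\ell$ and $C$, with the following property.
\begin{enumerate}
\item[(P1)] A path of $h$ steps stays within $C_1$ of the geodesic joining its ends. The distance between its ends lies in $[h(\ell-C_1),h(\ell+1)]$.
\end{enumerate}
We fix $C$ large in terms of $C_1$. Then the following also holds.
\begin{enumerate}
\item[(P2)] Distinct paths of $h$ steps from the same state end at distinct positions.
\end{enumerate}
Indeed, if the ends agreed, then (P1) would put the first two differing positions within $O(C_1)$ of each other. Note that the implicit constants in the estimate for $b$ do not depend on $\ell$.

\subsection{From collisions to a subspace}
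A \emph{block} is a path of $\lambda$ steps, where $\lambda$ is a large integer. Put $\theta=n(C_1+1)\lambda$. We regard a set of blocks as the edge set of a bipartite graph, with initial states on one side and terminal states on the other.

\begin{lemma}\label{lem:collision}
Let $c_0>0$, and let $\lambda$ be large in terms of $\ell$ and $c_0$. Let $\mathcal K$ be a nonempty $\Lambda(\fq)$-invariant set of blocks. Suppose that its initial states have degree at least $c_0b^\lambda$ and its terminal states have degree at least $c_0e^\theta$. Let $K$ be a connected component of $\mathcal K$, with stabilizer $\Delta\subset\Lambda(\fq)$.

Then the limit set of $\Delta$ spans a subspace $W\subset V\otimes\R$ of signature $(k',1)$ with $k'\geq k$. The Zariski closure of $\Delta$ contains $\Spin(W)$, and all initial states of $K$ lie within $O_{\ell,c_0}(1)$ of $P_W$.
\end{lemma}

\begin{proof}
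Let $P$ be any nonempty $\Delta$-invariant totally geodesic subspace, and write $\bar x$ for the projection of $x$ to $P$. Since $\Delta\backslash K$ is finite, some initial state $z$ of $K$ maximizes the distance $r=\dd(z,P)$. Let $h$ be a large integer, depending on $\ell$ and $c_0$. We claim that
\begin{equation}\label{eq:claim}
\dim P\geq k\quad\text{and}\quad r\leq2h(\ell+1).
\end{equation}

Suppose not, and let $\Sigma=[z,\bar z]\cup P$. In either case, only $\ll e^{(k-2)h(\ell+1)}$ points of $\mathcal N$ lie within $h(\ell+1)$ of $z$ and within a given constant of $\Sigma$. For large $\ell$ and $h$, this is less than $c_0b^h$. By (P2), some block of $K$ from $z$, ending at $z'$ say, is far from $\Sigma$ after $h$ steps.

By (P1) and thinness of the quadrilateral $z,z',\bar z',\bar z$, some point $w\in[z,z']$ with $\dd(z,w)=O_{\ell,c_0}(1)$ lies within $O(1)$ of $[z',\bar z']$. Hence
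\[
\dd(z',P)\geq\dd(z',w)+\dd(w,P)-O(1)\geq\lambda(\ell-C_1)+r-O_{\ell,c_0}(1).
\]
Every block of $K$ ending at $z'$ starts within $\lambda(\ell+1)$ of $z'$, and in the closed $r$-neighbourhood of $P$, which is convex. By \eqref{eq:proj}, all these blocks start in one ball of radius $(C_1+1)\lambda+O_{\ell,c_0}(1)$. By (P2) they have distinct initial states, so there are $\ll_{\ell,c_0}e^{(n-1)(C_1+1)\lambda}$ of them. This is less than $c_0e^\theta$, and \eqref{eq:claim} follows.

In particular, $\Delta$ preserves no point and no geodesic. As a subgroup of a cocompact lattice, it is therefore nonelementary. Its limit set spans the smallest invariant subspace $P_W$, to which \eqref{eq:claim} applies. The Lie algebra of the Zariski closure of $\Delta$ lies in $\mathfrak{so}(W)\oplus\mathfrak{so}(W^\perp)$, and it surjects onto $\mathfrak{so}(W)$ by \cite{CG}. The first summand is simple and noncompact, and the second is compact. So this Lie algebra contains $\mathfrak{so}(W)$.
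\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $0<\varepsilon<1$, and suppose that $B$ is as in \S\ref{sec:paths} with $\vol(B)\leq q^{\alpha_k-\varepsilon}$. We derive a contradiction for large $q$.

\subsection{Choice of parameters}
Put
\[
\tau_0=\frac{\alpha_k-\varepsilon/2}{k-1},\qquad\tau=\frac{\alpha_k-\varepsilon/4}{k-1}.
\]
Let $T$ be given by Proposition~\ref{prop:closing}, and let $D_0$ be the dimension of the space of polynomials of degree at most $2T$ on $\Cl^+(V)$. Choose integers $p$ and $m$ with
\[
(p+4D_0+2)\tau_0<p\tau,\qquad\kappa\tau_0(m-p)>8p\alpha_k,
\]
where $\kappa$ is as in Theorem~\ref{thm:gap}. Then fix $\ell$ large in terms of all of these, and set
\[
\lambda=\Big\lfloor\frac{\tau_0\log q}{p\ell}\Big\rfloor,\qquad s=\lambda(\ell+1).
\]
The ends of a block are at distance at most $s$, and $(p+4D_0+2)s\leq\tau\log q$.

Let $\mathcal V$ be the set of states modulo $\Lambda(\fq)$, so that $|\mathcal V|\ll q^{\alpha_k-\varepsilon}$. For large $\ell$ and $q$ we have
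\begin{equation}\label{eq:excess}
p\lambda\log b-\log|\mathcal V|\geq\tfrac\varepsilon4\log q\geq3p\theta.
\end{equation}

\subsection{A regular family of paths}
Fix an initial state, and let $\PP$ be the uniform measure on the paths $\omega$ of $m+p$ blocks issuing from it. Let $\tilde x_j$ be the state after $j$ blocks, and let $x_j\in\mathcal V$ be its class. Let $\omega_j$ be the class modulo $\Lambda(\fq)$ of the block from $\tilde x_j$ to $\tilde x_{j+1}$.

A \emph{window} is a pair $(i,j)$ with $0\leq i\leq j<m+p$ and $j\leq i+p$. For each window, define the random variable
\[
I_{ij}=-\log\PP(\omega_j\mid x_i,x_{j+1}).
\]
The Markov property gives
\[
\PP(\omega_j\mid x_i,x_{j+1})=b^{-\lambda}\,\frac{\PP(x_j\mid x_i)}{\PP(x_{j+1}\mid x_i)}.
\]
So for $0\leq i\leq m$,
\[
\sum_{j=i}^{i+p-1}I_{ij}=p\lambda\log b+\log\PP(x_{i+p}\mid x_i).
\]
For any $\delta>0$, the last probability is at least $\delta/|\mathcal V|$ outside an event of probability $\delta$.

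For $j\geq i\geq1$, the Markov property also gives $\PP(\omega_j\mid x_i,x_{j+1})=\PP(\omega_j\mid x_{i-1},x_i,x_{j+1})$. Therefore $\exp(I_{ij}-I_{i-1,j})$ has expectation at most $1$. By \eqref{eq:excess} and Markov's inequality, the following holds with probability at least $1/2$. For every $0\leq i\leq m$ there is $j(i)\in[i,i+p-1]$ with
\begin{equation}\label{eq:merge}
I_{i,j(i)}\geq\theta\quad\text{and, if }i\geq1,\quad I_{i-1,j(i)}\geq\theta.
\end{equation}

For a window and an integer $0\leq u\leq4D_0+2$, consider the cluster
\[
\CC_{ij}(u)=\CC\big(\tilde x_i,\tilde x_j;(j-i+u)s\big).
\]
It contains $1$ and has radius at most $\tau\log q$. Let $Y_{ij}(u)$ be its hull, and let $r_{ij}(u)\in[1,D_0]$ be the dimension of the space of restrictions to it of polynomials of degree at most $2T$. This number is nondecreasing in $u$. It depends on $\omega$ only through $(x_i,x_j)$, because
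\begin{equation}\label{eq:equiv}
\CC(\gamma y,\gamma'z;r)=\gamma\,\CC(y,z;r)\,\gamma'^{-1}\qquad(\gamma,\gamma'\in\Lambda(\fq)).
\end{equation}

Pass to an event of probability $\gg1$ on which \eqref{eq:merge} holds and all the $j(i)$ and $r_{ij}(u)$ are constant. Consider the boundedly many partitions of the set of paths by the values of $(x_i,x_j)$, for $i\leq j$. Repeatedly remove from our event any atom in which it has conditional probability less than $c_0$. Each atom is removed at most once, so each partition accounts for a loss of at most $c_0$. For a small constant $c_0>0$ we are left with an event $\Omega$ such that
\begin{equation}\label{eq:regular}
\PP(\Omega)\gg1,\qquad\PP(\Omega\mid x_i,x_j)\geq c_0\text{ on }\Omega.
\end{equation}

\subsection{Existence of a common rational subspace}
Call the windows $(i,j(i))$ and $(i-1,j(i))$ \emph{marked}. Let $(i,j)$ be marked, and let $\omega\in\Omega$. Let $\mathcal K$ be the set of all blocks whose class is $\omega'_j$ for some $\omega'\in\Omega$ with $x_i(\omega')=x_i(\omega)$.

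Given $(x_i,x_j)$, the block $\omega_j$ is uniformly distributed among $b^\lambda$ possibilities. Given $(x_i,x_{j+1})$, each value of $\omega_j$ that occurs in $\Omega$ has probability at most $e^{-\theta}$. By \eqref{eq:regular}, $\mathcal K$ satisfies the hypotheses of Lemma~\ref{lem:collision}. Let $K$ be the component containing the initial state $\tilde x_j$, and let $\Delta$ and $W_{ij}$ be as in that lemma. Note that $W_{ij}$ depends only on $x_i$ and $\tilde x_j$, and that it is $\Lambda(\fq)$-equivariant in $\tilde x_j$.

Call $u\in[0,4D_0]$ \emph{stable} for $(i,j)$ if $r_{ij}(u)=r_{ij}(u+2)$. Fewer than $2D_0$ values are unstable, so any two windows have a common stable value. We claim that for stable $u$,
\begin{equation}\label{eq:inv}
Y_{ij}(u)\cdot\Spin(W_{ij})=Y_{ij}(u).
\end{equation}

Put $y=\tilde x_i$ and $r=(j-i+u)s$. Let $z_1,z_2$ be initial states of $K$ with a common neighbour. Then $\dd(z_1,z_2)\leq2s$, so both $\CC(y,z_1;r)$ and $\CC(y,z_2;r)$ are contained in $\CC(y,z_2;r+2s)$. The spaces of restricted polynomials on these three clusters have the same dimension, so the three hulls coincide. Thus the hull of $\CC(y,z;r)$ is the same for all initial states $z$ of $K$. By \eqref{eq:equiv} it is right invariant under $\Delta$, and hence under the Zariski closure of $\Delta$. This proves \eqref{eq:inv}.

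By Proposition~\ref{prop:closing}(1), $W_{ij}$ is an $F$-subspace of signature $(k,1)$. Now let $(i',j')$ and $(i,j)$ be marked windows with $[i',j']\subset[i,j]$, and let $u$ be stable for both. Then $\CC_{i'j'}(u)\subset\CC_{ij}(u)$, and so
\[
\Spin(W_{i'j'})\subset Y_{i'j'}(u)\subset Y_{ij}(u).
\]
Proposition~\ref{prop:closing}(2) gives $W_{i'j'}=W_{ij}$. The window $(i-1,j(i))$ contains $(i,j(i))$ and is nested with $(i-1,j(i-1))$. Therefore all marked windows give the same subspace $W=W(\omega)$.

Put $j_0=j(0)$ and $j_1=j(m)$. We record three consequences for $\omega\in\Omega$.
\begin{itemize}
\item $W$ is determined by the first $j_0$ blocks.
\item $\tilde x_{j_0}$ and $\tilde x_{j_1}$ lie within $O(1)$ of $P_W$.
\item Given $W$, the state $\tilde x_{j_1}$ lies in one of at most $|\mathcal V|^2$ orbits of $\Lambda_W(\fq)$.
\end{itemize}
For the last point, fix $(x_m,x_{j_1})$. Two possible values of $\tilde x_{j_1}$ then differ by an element of $\Lambda(\fq)$. By equivariance this element preserves $W$, and Lemma~\ref{lem:index} applies.

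\subsection{Applying the spectral gap}
Fix the first $j_0$ blocks, and hence $W$. Let $Z_0\subset Z=\Lambda_W(\fq)\backslash P_W$ be the image of the set of points of $P_W$ within $C_1+2$ of $\mathcal S$.

The set $\mathcal N$ has $\ll\vol(B)$ orbits. So for any $x\in P_W$, there are only $\ll\vol(B)$ cosets $\Lambda(\fq)g$ in $\Lambda$ with $gx$ within $C_1+2$ of $\mathcal S$. Averaging over the deck group of $Z\to\Lambda_W\backslash P_W$ and using Lemma~\ref{lem:index}, we get
\[
\frac{\vol Z_0}{\vol Z}\ll\frac{\vol(B)}{[\Lambda_W:\Lambda_W(\fq)]}\ll q^{-\varepsilon}.
\]
By Theorem~\ref{thm:gap}, for large $q$ we have
\[
\|1_{Z_0}\mathcal A_{\ell+3}1_{Z_0}\|\leq C_2e^{(k-1-\kappa)\ell},
\]
with $C_2$ independent of $\ell$.

Let $h=(j_1-j_0)\lambda\geq(m-p)\lambda$. We count the paths of $h$ steps from $\tilde x_{j_0}$ that end in a given $\Lambda_W(\fq)$-orbit within $O(1)$ of $P_W$. By (P1), all positions of such a path lie within $C_1+1$ of $P_W$, except for $O(1)$ positions at each end. Discard these at the cost of a bounded factor.

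Replace each remaining position by the unit ball in $P_W$ about its projection. These balls lie above $Z_0$, and points in consecutive balls are at distance at most $\ell+3$. Each point of $P_W$ lies in the balls of boundedly many points of $\mathcal N$, with a bound independent of $\ell$. So, up to a constant factor per step, the number of paths is bounded by a sum of $O(1)$ matrix coefficients of $(1_{Z_0}\mathcal A_{\ell+3}1_{Z_0})^{h-O(1)}$ between indicator functions of unit balls in $Z$. This number is therefore
\[
\ll\big(C_3e^{(k-1-\kappa)\ell}\big)^h\leq b^he^{-\kappa\ell h/2},
\]
since $C_3$ is independent of $\ell$ and $\ell$ is large.

Finally, $\ell\lambda\geq\tau_0\log q/(2p)$, so our choice of $m$ gives $\kappa\ell h/2\geq2\alpha_k\log q$. Summing over the orbits and averaging over the first $j_0$ blocks, we obtain
\[
\PP(\Omega)\ll|\mathcal V|^2e^{-\kappa\ell h/2}\ll q^{-2\varepsilon}.
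\]
This contradicts \eqref{eq:regular} and proves Theorem~\ref{thm:main}.\qed

\section{Systoles}\label{sec:sys}

The lower bound in Corollary~\ref{cor:sys} follows by applying Theorem~\ref{thm:main} to a mass-minimizing cycle. For the upper bound we must show that a totally geodesic cycle is homologically nontrivial. The argument is that of Millson and Raghunathan \cite{MR}; we include it because we need the exact level $\fq$.

\begin{proof}[Proof of Corollary~\ref{cor:sys}]
Call $\fq$ \emph{good} if every isometry of $L$ that is trivial modulo $\fq$ preserves $\HH^n$. We first check that the good primes include a set of positive density.

The spinor norms of the finitely generated group $\mathrm{SO}(L)$ form a finite subgroup $\mathcal E\subset F^\times/F^{\times2}$. An element of $\mathrm{SO}(L)$ preserves $\HH^n$ if and only if its spinor norm is positive at the identity embedding. An isometry that is trivial modulo $\fq$ has determinant $1$ and is a square in $\mathrm{SO}(L_\fq)$. Its spinor norm is thus a square in $F_\fq$. So $\fq$ is good whenever its Frobenius element in $F(\sqrt{\mathcal E})/F$ is complex conjugation at the identity embedding. Chebotarev's theorem gives the positive density.

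Let $\fq$ be good. Let $W$ be the span of $e_0,\dots,e_k$, and let $W^*$ be the span of $e_0,e_{k+1},\dots,e_n$. Let $\sigma$ and $\sigma^*$ be the orthogonal involutions with these fixed spaces. The subspaces $P_W$ and $P_{W^*}$ project to closed oriented submanifolds of $M_\fq$ of complementary dimensions, and they meet transversally at one point of $\HH^n$.

Suppose that $\gamma P_{W^*}$ meets $P_W$, where $\gamma\in\Gamma(\fq)$. The commutator of $\sigma$ and $\gamma\sigma^*\gamma^{-1}$ lies in $\Gamma(\fq)$ and fixes a point, so it is trivial. Reducing modulo $\fq$ shows that the two involutions have no common $(-1)$-eigenvector. Hence $\gamma^{-1}e_j\in W^*$ for $j>k$.

These vectors span an orthogonal summand of $L\cap W^*$. By comparing determinants, its complement is generated by a vector $v$ with $Q(v)=Q(e_0)$. We may choose the sign so that $v\equiv e_0$ modulo $\fq$. Let $\delta$ be the isometry with
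\[
\delta e_0=v,\qquad\delta e_i=e_i\quad(1\leq i\leq k),\qquad\delta e_j=\gamma^{-1}e_j\quad(j>k).
\]
As $\fq$ is good, $\delta\in\Gamma(\fq)$. Moreover $\delta$ preserves $W^*$ and $\gamma\delta$ preserves $W$. So the pair $(P_W,\gamma P_{W^*})$ is the image of $(P_W,P_{W^*})$ under $\gamma\delta$.

The two submanifolds therefore have intersection number $\pm1$. The first is thus nontrivial in homology, over $\Z$ and over $\Z/2$, and its volume is $\ll q^{k(k+1)/2}$.
\end{proof}

\begin{remark}
Let $n=2k\geq14$, and give $M_\fq$ the triangulation induced by a fixed triangulation of $\HH^n$ that is invariant under the isometries of $L$ preserving $\HH^n$. The homological code in degree $k$ has length $N\asymp q^{k(2k+1)}$. Its distance is $\gg\sys_k(M_\fq)$, with coefficients in $\Z/2$, by \cite[\S2]{GL}. After one barycentric subdivision, the fixed set $P_W$ of $\sigma$ is a subcomplex. So for good $\fq$ the distance is also $\ll q^{k(k+1)/2}$, and it equals $N^{(k+1)/(4k+2)+o(1)}$.
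\end{remark}

\end{document}
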